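\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}

\title{Off-diagonal hypergraph Ramsey numbers\\ just above polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\ge3$, we prove that $r(H,K_n^{(k)})$ is polynomial in $n$ if and only if $H$ is contained in an iterated blowup of an edge. This was known only for $k=3$. For every other $H$ with at most $t$ tight components, we prove a lower bound $2^{\Omega((\log n)^{1+\gamma})}$ with $\gamma$ of order $1/\log t$. For $k=3$, the best previous $\gamma$ was of order $1/t$. We also show that $\gamma$ must tend to zero: for all $k\ge3$ and $j\ge1$, there is a $k$-graph whose Ramsey number is $2^{\Theta((\log n)^{1+1/j})}$.
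\end{abstract}

\section{Introduction}

For a $k$-uniform hypergraph ($k$-graph) $H$, let $r(H,n)=r(H,K_n^{(k)})$ be the least $N$ such that every $N$-vertex $k$-graph contains a copy of $H$ or an independent set of size $n$. We call $H$ \emph{iterated $k$-partite} if it is contained in an iterated blowup of an edge. The \emph{tight components} of $H$ are the components of the graph on $E(H)$ in which two edges are adjacent when they share at least two vertices. Throughout, $k\ge3$ and $\log=\log_2$.

\subsection*{Previous results}

Erd\H{o}s and Hajnal \cite{EH72} showed that iterated tripartite $3$-graphs have polynomial Ramsey numbers. Conlon, Fox, Gunby, He, Mubayi, Suk, Verstra\"ete and Yu \cite{C8} conjectured the converse. For a $3$-graph $H$ that is not iterated tripartite, the following general lower bounds are known.
\begin{itemize}
\item If $H$ has at most two tight components, then $\log r(H,n)=\Omega(\log^2n)$. This is the main theorem of \cite{C8}.
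\item Conlon, He, Nie and Post \cite{CHNP} proved that $\log r(H,n)$ is $\Omega(\log^2n/\log\log n)$ for at most four tight components, and $\Omega(\log^{3/2}n/\sqrt{\log\log n})$ for five.
\item Gishboliner, Hajebi and Li \cite{GHL} proved the conjecture, showing that $\log r(H,n)=\Omega((\log n)^{1+1/(6h)})$ when $H$ has $h$ edges. Together with the quotient lemma of \cite{CHNP}, their construction gives an exponent $1+\Theta(1/t)$ for $t$ tight components.
\end{itemize}
The analogous classification for $k\ge4$ was proposed in \cite[Section 4]{C8} and proved there for one tight component. It has remained open; see Bai, Hu, Liu and Wang \cite{BHLW} for recent partial results.

In the other direction, He, Nie, Post and Verstra\"ete \cite{HNPV} found a $3$-graph with $\log r(H,n)=\Theta(\log^2n)$, and further examples appear in \cite{CHNP}. To our knowledge, no superpolynomial $r(H,n)$ was known to grow more slowly than this.

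\subsection*{New results}

Put $\theta_3=2$, and $\theta_k=(2k-2)/(2k-3)$ for $k\ge4$.

\begin{theorem}\label{thm:lower}
Let $k\ge3$ and $t\ge2$, and let $s\ge0$ be the least integer with $3\theta_k^s>t$. There is $c=c(k,t)>0$ such that, for all large $n$, every $k$-graph $H$ that has at most $t$ tight components and is not iterated $k$-partite satisfies
\[
r(H,n)\ge 2^{c(\log n)^{1+1/(2s+1)}}.
\]
One construction avoids all such $H$ simultaneously. Moreover, $2s+1\le2\log t$ if $k=3$, and $2s+1\le3k\log t$ for every $k$.
\end{theorem}

\begin{corollary}\label{cor:class}
For every $k\ge3$ and every $k$-graph $H$, we have $r(H,n)\le n^{O(1)}$ if and only if $H$ is iterated $k$-partite.
\end{corollary}

For $t=2$, Theorem~\ref{thm:lower} gives the bound of \cite{C8} in every uniformity. For $k=3$, it improves the known bound for every $t\ge6$, replacing $1+\Theta(1/t)$ by $1+1/(2\log t)$. (For $k=3$ and $3\le t\le5$, the bounds of \cite{CHNP} are stronger.)

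Our second theorem shows that the form of this bound is the right one: the exponent must tend to $1$ as $t$ grows. It also determines infinitely many distinct growth rates between $n^{O(1)}$ and $n^{\log n}$.

\begin{theorem}\label{thm:exact}
For all $k\ge3$ and $j\ge1$ there is a $k$-graph $H_{k,j}$ with
\[
r(H_{k,j},n)=2^{\Theta((\log n)^{1+1/j})}.
\]
\end{theorem}

For specific hypergraphs our construction can give more than Theorem~\ref{thm:lower}. The Fano plane was singled out in \cite{C8}. Applying \cite{GHL} to the Fano plane minus a line gives the exponent $37/36$.

\begin{proposition}\label{prop:fano}
The Fano plane $P$ satisfies $r(P,n)\ge2^{\Omega(\log^{3/2}n)}$.
\end{proposition}

\paragraph{Methods.}
We follow \cite{CHNP} in sparsifying a lexicographic power of a smaller construction. Their sparsification uses random labels on pairs, which do not exclude linear hypergraphs. We add a second sparsification. It gives each vertex a random label at each level, as in \cite[Lemma 3.2]{C8}, and requires the labels of an edge to form an edge in a hypergraph of large girth. Each use multiplies the size of the smallest obstruction by $\theta_k$, so $O_k(\log t)$ uses suffice. For the upper bound in Theorem~\ref{thm:exact}, we merge vertices into larger and larger classes over $j$ rounds. All proofs are self-contained.

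\section{Preliminaries}

We write $v(G)$, $e(G)$ and $\alpha(G)$ for the number of vertices, the number of edges and the independence number. We use the following double count several times. If $p\le R\le N$ and every $R$-subset of an $N$-set contains a member of a family $\mathcal A$ of $p$-sets, then
\begin{equation}\label{eq:count}
|\mathcal A|\ge\binom Np\Big/\binom Rp\ge(N/R)^p.
\end{equation}

The \emph{lexicographic power} $Q^\ell$ of a $k$-graph $Q$ has vertex set $V(Q)^\ell$. A set of $k$ words is an edge if, for some $i$, the words agree in all coordinates before $i$ and their $i$th coordinates form an edge of $Q$. We call $i$ the \emph{level} of the edge, and we call this edge of $Q$ its \emph{trace}. Let $\mathsf E$ be the $k$-graph on $[k]$ with one edge. The iterated $k$-partite $k$-graphs are the subgraphs of the powers $\mathsf E^\ell$.

A \emph{weak homomorphism} $\phi:H\to Q$ is a map of vertex sets that sends each edge either to a single vertex or onto an edge. These maps are closed under composition. The \emph{image} $\phi(H)$ has vertex set $\phi(V(H))$, and its edges are the edges of $Q$ that are images of edges of $H$.

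Suppose that $\phi:H\to Q^\ell$ is a nonconstant weak homomorphism. Let $i$ be the first coordinate in which it is nonconstant, and put $\widehat\phi(x)=\phi(x)_i$. Every edge of $\phi(H)$ has level at least $i$, so $\widehat\phi:H\to Q$ is a nonconstant weak homomorphism. If $H\subseteq Q^\ell$ has at least two vertices and $\phi$ is the inclusion, we write $\widehat H=\widehat\phi(H)$. The edges of $\widehat H$ are the traces of the edges of $H$ of level $i$.

Call $H$ \emph{rigid} if $v(H)\ge2$ and every weak homomorphism $H\to\mathsf E$ is constant. A rigid $k$-graph has no isolated vertices. Let $\mu(G)$ be the least number of edges in a rigid subgraph of $G$, or $\infty$ if there is none.

\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item[(a)] A $k$-graph that is not iterated $k$-partite has a rigid subgraph.
\item[(b)] The image of a rigid $k$-graph under a nonconstant weak homomorphism is rigid.
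\item[(c)] Every $k$-graph $G$ has $\mu(G)\ge3$.
\item[(d)] If $H\subseteq G$ is rigid and $e(H)=\mu(G)$, then $v(H)\le\frac{k-1}{\theta_k}e(H)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $H$ has no rigid subgraph and $v(H)\ge2$. Take a nonconstant weak homomorphism $\chi:H\to\mathsf E$. By induction on $v(H)$, the subgraphs induced by its fibres all embed in some $\mathsf E^\ell$. Prefixing the word of each vertex $x$ by $\chi(x)$ embeds $H$ in $\mathsf E^{\ell+1}$.

Part (b) follows by composition. Part (c) holds because a $k$-graph with at most two edges is $k$-partite.

(d) Let $k=3$, and identify $V(\mathsf E)$ with $\mathbb F_3$. The weak homomorphisms to $\mathsf E$ are the solutions of the equations $\chi(x)+\chi(y)+\chi(z)=0$, one for each edge $xyz$. By rigidity the solution space has dimension one, so $v(H)\le e(H)+1$.

Let $k\ge4$. Suppose that some edge $e$ contains $k-2$ vertices of degree one in $H$. Delete $e$ and these $k-2$ vertices. What remains has at least two vertices and fewer than $\mu(G)$ edges, so it has a nonconstant weak homomorphism to $\mathsf E$. Extend this map to be constant on $e$ if the two remaining vertices of $e$ have equal values, and bijective on $e$ otherwise. This contradicts rigidity. Hence every edge has at least three vertices of degree at least two, and
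\[
v(H)=\sum_{e\in E(H)}\sum_{x\in e}\frac1{\deg x}\le\Big(k-\frac32\Big)e(H)=\frac{k-1}{\theta_k}e(H).\qedhere
\]
\end{proof}

\section{Two sparsifications}

In this section $Q$ is a $k$-graph on $[q]$, where $q\ge k$. We put $a=\alpha(Q)\ge k-1$, and $m$ is a positive integer.

The first lemma is the $k$-uniform version of the construction of Conlon, He, Nie and Post \cite[Section 2.2]{CHNP}, with the same proof.

\begin{lemma}\label{lem:pair}
There is a spanning subgraph $G\subseteq Q^m$ with $\log\alpha(G)=O_k(m\log a+\log q)$ in which any two edges sharing at least two vertices have the same trace.
\end{lemma}

\begin{proof}
Label each pair of words independently with a uniformly random $k$-subset of $[q]$. Keep an edge of $Q^m$ if all its pairs are labelled with its trace. The trace condition then holds, and each edge is kept with probability at least $q^{-k^3}$.

In an independent set of $Q^m$, the letters that follow any given prefix form an independent set of $Q$. Thus $\alpha(Q^m)<R:=a^m+1$. By \eqref{eq:count}, a set of $u\ge R$ words spans at least $(u/R)^k$ edges of $Q^m$. We can greedily select at least $u^2/(k^2R^k)$ of them with no pair in common, and these are kept independently. The expected number of independent $u$-sets in $G$ is therefore at most
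\[
q^{mu}\exp\big(-u^2/(k^2R^kq^{k^3})\big).
\]
This is less than $1$ once $u>k^2R^kq^{k^3}m\ln q$.
\end{proof}

Next we need a version of the standard random construction of hypergraphs of large girth \cite{EH66}. A \emph{Berge cycle} of length $i\ge2$ is a cycle of length $2i$ in the vertex--edge incidence graph.

\begin{lemma}\label{lem:girth}
For $g\ge2$ there is a positive integer $C_0=C_0(k,g)$ with the following property. If $B\ge2$ and $w\ge B^{C_0}$, then there is a $w$-vertex $k$-graph with no Berge cycle of length at most $g$ such that, for any $k$ disjoint sets of size at least $w/B$, some edge meets all of them.
\end{lemma}

\begin{proof}
Include each $k$-set independently with probability $p=w^{1-k+1/(2g)}$. The expected number of Berge cycles of length at most $g$ is at most $\sum_{i=2}^g(w^{k-1}p)^i\le g\sqrt w$. So with probability at least $1/2$ there are at most $2g\sqrt w$ of them. The probability that some $k$ disjoint sets of size at least $w/(2B)$ have no edge meeting all of them is at most
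\[
2^{kw}\exp\big(-w^{1+1/(2g)}/(2B)^k\big).
\]
For large $C_0$, this is less than $1/2$, and also $2g\sqrt w\le w/(2B)$. Fix an outcome with both good properties. Mark one vertex on each short cycle and delete all edges containing a marked vertex. Every set of size at least $w/B$ has at least $w/(2B)$ unmarked vertices, so the result is as required.
\end{proof}

The following lemma is the main step of the lower bound.

\begin{lemma}\label{lem:forest}
For $g\ge2$ there is a spanning subgraph $G\subseteq Q^{m^2}$ with
\[
\log\alpha(G)=O_{k,g}(m^2\log a+m\log q)
\]
such that every $H\subseteq G$ with at least two vertices and at most $g$ edges satisfies
\begin{equation}\label{eq:forest}
v(H)\ge(k-1)e(\widehat H)+1.
\end{equation}
Moreover, $\mu(G)\ge\min\{g+1,\theta_k\mu(Q)\}$.
\end{lemma}

\begin{proof}
Put $\ell=m^2$, $D=q^m$, $B=2qD$ and $A=B^{C_0}$. Let $\Gamma$ be the $k$-graph given by Lemma~\ref{lem:girth} on the vertex set $[q]\times[A]$. Its size threshold is $qA/B=A/(2D)$.

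\medskip\noindent\emph{The labels.}
We choose maps $c_1,\dots,c_\ell:[q]^\ell\to[A]$ such that
\begin{equation}\label{eq:labels}
\text{if $|X|\ge A$, then $|c_i(X)|<A/(2D)$ for fewer than $2m$ values of $i$.}
\end{equation}
It suffices to consider sets of size exactly $A$. Choose all labels independently and uniformly. For fixed $X$ and $i$, the probability that $|c_i(X)|<A/(2D)$ is at most $2^A(2D)^{-A}=D^{-A}$. These events are independent for different $i$. So \eqref{eq:labels} fails with probability at most
\[
q^{\ell A}\,2^\ell\,D^{-2mA}=2^\ell q^{-\ell A}<1.
\]
Fix labels satisfying \eqref{eq:labels}. Keep an edge $e$ of $Q^\ell$ of level $i$ if and only if
\[
\{(x_i,c_i(x)):x\in e\}\in E(\Gamma).
\]
This defines $G$.

\medskip\noindent\emph{Independent sets.}
Let $S$ be independent in $G$, with $|S|\ge A$. For a word $\sigma$ of length $i\le\ell$, let $S_\sigma$ be the set of words in $S$ that begin with $\sigma$. Call $\sigma$ \emph{heavy} if $|S_\sigma|\ge A$. For $i\ge1$, call $\sigma$ \emph{rich} if $|c_i(S_\sigma)|\ge A/(2D)$, and \emph{poor} otherwise.

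A word $\sigma$ of length $i-1$ has at most $a$ rich one-letter extensions. Otherwise there is an edge $\{u_1,\dots,u_k\}$ of $Q$ with every $\sigma u_s$ rich. The $k$ sets $\{u_s\}\times c_i(S_{\sigma u_s})$ are disjoint and have size at least $A/(2D)$. An edge of $\Gamma$ meeting all of them gives an edge of $G$ inside $S$, a contradiction.

A heavy word $\sigma$ has fewer than $2m$ poor prefixes. Indeed, if its prefix of length $i$ is poor, then $|c_i(S_\sigma)|<A/(2D)$, so we may apply \eqref{eq:labels} to $S_\sigma$. To count the heavy words of a given length, first choose the lengths of the poor prefixes and then choose the letters in order. This gives at most $2^\ell a^\ell q^{2m}$ words.

The empty word is heavy, and no word of length $\ell$ is heavy. Thus every member of $S$ begins with a non-heavy one-letter extension of a heavy word. It follows that
\[
|S|\le\ell\,(2a)^\ell q^{2m}\cdot qA.
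\]
Since $A=(2q^{m+1})^{C_0}$, this is the required bound.

\medskip\noindent\emph{Small subgraphs.}
Let $H$ be as in the statement, and let $i$ be the first coordinate that is nonconstant on $V(H)$. The map $x\mapsto(x_i,c_i(x))$ sends $V(H)$ and the edges of $H$ of level $i$ onto a subgraph $T$ of $\Gamma$. We have $v(T)\le v(H)$ and $e(\widehat H)\le e(T)\le g$. Hence the incidence graph of $T$ is a forest, so $k\,e(T)\le v(T)+e(T)-1$. This proves \eqref{eq:forest}.

Finally, suppose that $\mu(G)\le g$, and take a rigid $H\subseteq G$ with $\mu(G)$ edges. By Lemma~\ref{lem:rigid}(b), $\widehat H$ is a rigid subgraph of $Q$. By \eqref{eq:forest} and Lemma~\ref{lem:rigid}(d),
\[
(k-1)\mu(Q)+1\le v(H)\le\frac{k-1}{\theta_k}\mu(G)+1.
\]
So $\mu(G)\ge\theta_k\mu(Q)$.
\end{proof}

\section{The general lower bound}

Call a sequence $(G_m)_{m\ge k}$ of $k$-graphs a \emph{$j$-sequence} if
\[
\log v(G_m)=m^{j+1}\qquad\text{and}\qquad\log\alpha(G_m)=O(m^j).
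\]
The complete $k$-graphs on $2^m$ vertices form a $0$-sequence. When applied to each $G_m$ with parameter $m$, Lemma~\ref{lem:pair} turns a $j$-sequence into a $(j+1)$-sequence, and Lemma~\ref{lem:forest} turns it into a $(j+2)$-sequence. If $j\ge1$ and every member of a $j$-sequence is $H$-free, then taking $m=\lfloor\varepsilon(\log n)^{1/j}\rfloor$ for a small constant $\varepsilon>0$ gives
\begin{equation}\label{eq:seq}
r(H,n)\ge2^{\Omega((\log n)^{1+1/j})}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Start with the complete $k$-graphs and apply Lemma~\ref{lem:forest} $s$ times, with $g=t$. We obtain a $2s$-sequence $(Q_m)$ with $\mu(Q_m)\ge\min\{t+1,3\theta_k^s\}>t$. Apply Lemma~\ref{lem:pair} once to obtain a $(2s+1)$-sequence $(G_m)$.

Suppose that $H\subseteq G_m$ has at most $t$ tight components and is not iterated $k$-partite. All edges in one tight component have the same trace, so the edges of $H$ have at most $t$ different traces. Take a rigid subgraph $F\subseteq H$. Then $\widehat F$ is a rigid subgraph of $Q_m$ with at most $t$ edges, a contradiction. Now apply \eqref{eq:seq}.

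It remains to estimate $s$. If $t=2$, then $s=0$. Otherwise $3\theta_k^{s-1}\le t$. For $k=3$ this gives $2s+1\le2\log(t/3)+3\le2\log t$. In general $\ln\theta_k\ge1/(2k-2)$, so $2s+1\le(4k-4)\ln(t/3)+3\le3k\log t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
One direction follows from Theorem~\ref{thm:lower}. We recall the standard argument for the other. Given a $k$-graph $F$ and a vertex $x$, form $F'$ by replacing $x$ with $k$ copies and adding the edge that consists of these copies. Every $\mathsf E^\ell$ arises from a single vertex by such steps.

Put $p=v(F)$ and $R=\max\{p,r(F,n)\}$. By \eqref{eq:count}, an $N$-vertex $k$-graph with $N\ge R$ and $\alpha<n$ admits at least $(N/R)^p$ embeddings of $F$. So some embedding of $F-x$ extends in at least $N/R^p$ ways. If $N\ge nR^p$, the possible images of $x$ contain an edge. Thus $r(F',n)\le nR^p$, and each step preserves polynomial growth.
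\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fano}]
Consider a nonconstant weak homomorphism from $P$. A fibre containing two points contains the line through them, so every nonempty fibre is a point or a line. Any two lines meet, so at most one fibre is a line. If there is such a fibre, the other six lines contain the six distinct pairs of the remaining four points. In either case the image has at least six edges. Since $7<2\cdot6+1$, inequality \eqref{eq:forest} shows that one application of Lemma~\ref{lem:forest} to the complete $3$-graphs, with $g=7$, gives a $P$-free $2$-sequence.
\end{proof}

\section{Collapsing hypergraphs}

We now turn to Theorem~\ref{thm:exact}. For a $k$-graph $F$, define equivalence relations $\sim_0,\sim_1,\dots$ on $V(F)$ as follows. The relation $\sim_0$ is equality. The relation $\sim_{i+1}$ is the smallest equivalence relation that contains $\sim_i$ and obeys this rule: $z\sim_{i+1}z'$ whenever, for some $1\le a\le k-2$, there are edges $\{u_1,\dots,u_k\}$ and $\{u'_1,\dots,u'_k\}$ with
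\begin{equation}\label{eq:rule}
u_s\sim_i z\ \text{ and }\ u'_s\sim_i z'\quad(s\le a),\qquad\qquad u_s\sim_i u'_s\quad(s>a).
\end{equation}
For $k=3$, the rule merges the third vertices of two edges whose other two vertices have already been matched. By induction on $i$, vertices that are $\sim_i$-equivalent in a subgraph of $F$ are also $\sim_i$-equivalent in $F$.

A nonempty $k$-graph is \emph{$j$-collapsing} if
\begin{itemize}
\item every $\sim_j$-class contains an edge, and
\item for any two distinct $\sim_j$-classes, some edge lies in their union and meets both.
\end{itemize}
An isolated vertex always forms a class on its own, so a $j$-collapsing $k$-graph has no isolated vertices.

The \emph{product} $F_1\times\dots\times F_p$ has vertex set $\prod_hV(F_h)$. A set of $k$ tuples is an edge if, for every $h$, their $h$th coordinates form an edge of $F_h$.

\begin{proposition}\label{prop:prod}
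Let $j\ge1$. If $F_1,\dots,F_p$ are $j$-collapsing and $H=F_1\times\dots\times F_p$, then $r(H,n)\ge2^{\Omega((\log n)^{1+1/j})}$.
\end{proposition}

\begin{proof}
The argument follows the chains of quotients in \cite[Section 2]{CHNP}. Let $Q_0$ be the complete $k$-graph on $2^m$ vertices, and obtain $Q_{i+1}$ from $Q_i$ by Lemma~\ref{lem:pair}. By \eqref{eq:seq}, it suffices to show that $Q_j$ is $H$-free.

Suppose that $\phi_0:H\to Q_j$ is an embedding, and put $\phi_{i+1}=\widehat{\phi_i}$ for $0\le i<j$. Each $\phi_i:H\to Q_{j-i}$ is a nonconstant weak homomorphism. Call a product of $\sim_i$-classes, one from each factor, an \emph{$i$-box}. We show by induction that $\phi_i$ is constant on every $i$-box. This is trivial for $i=0$.

Assume it for $i$. Since $\phi_{i+1}$ is a coordinate of $\phi_i$, it is also constant on $i$-boxes. We may change one factor at a time, say the first. So it suffices to show that $\phi_{i+1}(z,w_1)=\phi_{i+1}(z',w_1)$ whenever $z,z'\in V(F_1)$ satisfy \eqref{eq:rule} and $w_1$ is any tuple of remaining coordinates.

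No factor has an isolated vertex, so we can choose $w_2,\dots,w_k$ such that $w_1,\dots,w_k$ form an edge in each remaining coordinate. For every permutation $\pi$ of $[k]$, the sets
\[
e=\{(u_s,w_{\pi(s)}):s\in[k]\},\qquad e'=\{(u'_s,w_{\pi(s)}):s\in[k]\}
\]
are edges of $H$. By induction, their $\phi_i$-values agree at every position $s>a$, and in particular at positions $k-1$ and $k$. If $\phi_{i+1}$ takes the same value at these two positions, then it sends both edges to that one vertex. Otherwise $\phi_i(e)$ and $\phi_i(e')$ are edges sharing two vertices, with traces $\phi_{i+1}(e)$ and $\phi_{i+1}(e')$. These traces are equal by Lemma~\ref{lem:pair}. In both cases, $\phi_{i+1}$ takes the same multiset of values on $e$ as on $e'$.

Let $\delta_s$ be the real indicator vector of $\phi_{i+1}(z,w_s)$ minus that of $\phi_{i+1}(z',w_s)$. Cancelling the positions $s>a$ and varying $\pi$, we get $\sum_{s\in S}\delta_s=0$ for every $a$-subset $S$ of $[k]$. Since $1\le a<k$, all the $\delta_s$ are equal, and hence zero. This completes the induction.

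Now take two $j$-boxes that differ in exactly one factor. In that factor, choose an edge that lies in the union of the two classes and meets both. In each other factor, choose an edge inside the common class. Together they give an edge of $H$ that lies in the union of the two boxes and meets both. The map $\phi_j$ takes at most two values on this edge, so it is constant on it, as $k\ge3$. Thus $\phi_j$ takes the same value on all $j$-boxes, a contradiction.
\end{proof}

\section{The matching upper bound}

\begin{proposition}\label{prop:upper}
For $k\ge3$ and $j\ge1$ there are constants $M^*$ and $C^*$ such that the following holds for all $n\ge2$. Every $k$-graph with independence number less than $n$ and at least $2^{C^*(\log n)^{1+1/j}}$ vertices has a $j$-collapsing subgraph with at most $M^*$ vertices.
\end{proposition}

We will build larger and larger sets whose vertices can be made equivalent by adding a bounded number of auxiliary vertices. The difficulty is that each auxiliary vertex must itself be equivalent to the vertices of a large set. Lemma~\ref{lem:closure} is designed to ensure this.

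\subsection{A lemma on several relations}

\begin{lemma}\label{lem:sample}
Let $D,P$ be positive integers and let $|X|\ge2D$. Let $\mathcal B$ be a family of nonempty subsets of $X$ of size at most $P$, with at most $\eta|X|^p$ members of size $p$ for each $p$. If $\eta\le(2D)^{-P}/P$, then some $D$-subset of $X$ contains no member of $\mathcal B$.
\end{lemma}

\begin{proof}
Keep each element independently with probability $2D/|X|$. The expected number of surviving members of $\mathcal B$ is at most $1$. Deleting one element from each leaves at least $2D-1\ge D$ elements in expectation.
\end{proof}

Let $R_1,\dots,R_M\subseteq I^k$ be relations and let $x\in J\subseteq I$. An element $x'\in I\setminus(J\setminus\{x\})$ is a \emph{clone} of $x$ with respect to $J$ if, for every $b$ and every tuple in $J^k$, replacing all occurrences of $x$ by $x'$ does not change whether the tuple is in $R_b$.

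\begin{lemma}\label{lem:closure}
For every $M\ge1$ there is $L=L(k,M)$ with the following property. Let $d\ge2$ be an integer and let $|I|\ge d^L$. Suppose that $R_b\cap X^k$ contains a nonconstant tuple for every $b\in[M]$ and every $d$-set $X\subseteq I$. Then there is a nonempty $J\subseteq I$ with $|J|\le k^M$ such that every $x\in J$
\begin{enumerate}
\item[(a)] occurs in a nonconstant tuple of $R_b\cap J^k$, for every $b\in[M]$, and
\item[(b)] has at least $|I|/d^L$ clones with respect to $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal E_b$ be the family of sets of entries of nonconstant tuples in $R_b$. Call a nonempty set \emph{$b$-covered} if it has at most $k^b$ elements and, for each $1\le b'\le b$, it is a union of members of $\mathcal E_{b'}$. Put $D_b=(k(2d)^k)^b$. We first show that every $D_b$-subset of $I$ contains a $b$-covered set. For $b=0$, take a singleton.

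Assume this for $b$, and let $|X|=D_{b+1}$. For $f\subseteq X$, put
\[
N(f)=\{x\in X\setminus f: f\cup\{x\}\in\mathcal E_{b+1}\}.
\]
By induction, fewer than $D_b$ elements of $N(f)$ lie in no $b$-covered subset of $N(f)$. Call a member $e\subseteq X$ of $\mathcal E_{b+1}$ \emph{bad} if some $x\in e$ lies in no $b$-covered subset of $N(e\setminus\{x\})$. There are at most $D_b|X|^{p-1}$ bad members of size $p$, and $D_b/|X|=(2d)^{-k}/k$. By Lemma~\ref{lem:sample}, some $d$-subset of $X$ contains no bad member. By hypothesis, it contains some $e\in\mathcal E_{b+1}$.

For each $x\in e$, choose a $b$-covered set $J_x$ with $x\in J_x\subseteq N(e\setminus\{x\})$. The union of the sets $J_x$ contains $e$, and each $y\in J_x$ lies in $(e\setminus\{x\})\cup\{y\}\in\mathcal E_{b+1}$. So this union is $(b+1)$-covered, which completes the induction.

Now put $P=k^M$ and $T=2^{MP^k}$. Since $D_M\le d^{O_{k,M}(1)}$, we can choose $L$, independently of $d$, so that
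\[
d^L\ge2D_M\qquad\text{and}\qquad Td^{-L}\le(2D_M)^{-P}/P.
\]
Let $\mathcal B$ consist of the nonempty sets $J$ of size at most $P$ for which (b) fails for some $x\in J$. For a fixed set $f=J\setminus\{x\}$, being clones is an equivalence relation on $I\setminus f$ with at most $T$ classes. At most $T|I|/d^L$ elements lie in classes of size less than $|I|/d^L$. Hence $\mathcal B$ has at most $Td^{-L}|I|^p$ members of size $p$. By Lemma~\ref{lem:sample}, some $D_M$-set contains no member of $\mathcal B$. An $M$-covered subset of it satisfies (a) and (b).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}

\emph{Parameters.} Define
\[
M_0=1,\qquad M_{i+1}=M_i+kM_i^2(k^{M_i}+1)^k,\qquad L_i=L(k,M_i).
\]
Fix an integer $C$ with $2^{C-L_i}\ge2^{j+1}M_i$ for all $i<j$. These constants depend only on $k$ and $j$. Put
\[
\lambda=\lceil(\log n)^{1/j}\rceil,\qquad\Lambda=C\lambda,\qquad d_i=2^{\lambda^{j-i}}\quad(0\le i\le j).
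\]
Thus $d_0\ge n$, $d_j=2$ and $d_{i+1}^\Lambda=d_i^C$. Since $n^\Lambda d_0^{C+1}=2^{O(\lambda^{j+1})}$, it suffices to consider a $k$-graph with at least $n^\Lambda d_0^{C+1}$ vertices and independence number less than $n$.

\medskip\noindent\emph{A critical subgraph.}
We use a device familiar from work on the Erd\H{o}s--Hajnal conjecture (see, for example, \cite{CSSS}). Among the nonempty induced subgraphs that maximize $v(G)/\alpha(G)^\Lambda$, choose $G$ with the fewest vertices, and put $N=v(G)$. Then $N\ge N/\alpha(G)^\Lambda\ge d_0^{C+1}$. Moreover:
\begin{quote}
$(*)$\quad If $d\ge2$ and $A_1,\dots,A_d\subseteq V(G)$ are disjoint sets of size at least $Nd^{-\Lambda}$, then some edge lies in their union but in no single $A_s$.
\end{quote}
Indeed, otherwise $\sum_s\alpha(G[A_s])\le\alpha(G)$, so $\alpha(G[A_s])\le\alpha(G)/d$ for some $s$. Then $|A_s|/\alpha(G[A_s])^\Lambda\ge N/\alpha(G)^\Lambda$ and $|A_s|<N$, contrary to the choice of $G$.

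Put $n_0=1$, and $n_i=\lceil Nd_i^{-\Lambda}\rceil$ for $1\le i\le j$. For $i\ge1$ we have $Nd_i^{-\Lambda}\ge Nd_0^{-C}\ge n$. So for $i\ge1$, every set of $n_i$ vertices contains an edge. Also
\begin{equation}\label{eq:ratio}
N/n_i\ge d_i^C/2\qquad(0\le i\le j).
\end{equation}

\medskip\noindent\emph{Growing the classes.}
Let $\rho\in K\subseteq V(G)$ and $v\in V(G)$. An \emph{$i$-certificate} for $(v,\rho,K)$ is a set $W\supseteq K\cup\{v\}$ of at most $M_i$ vertices such that, in $G[W]$,
\begin{itemize}
\item $v\sim_i\rho$, and
\item every vertex of $W$ is $\sim_i$-equivalent to a vertex of $K$.
\end{itemize}

\begin{claim}
Let $0\le i\le j$, and let $U\subseteq V(G)$ have size at least $2^{i-j}N$. There is a nonempty $K\subseteq V(G)$ such that, for every $\rho\in K$, there are at least $n_i$ vertices $v\in U$ for which $(v,\rho,K)$ has an $i$-certificate.
\end{claim}

\begin{proof}
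For $i=0$, let $K$ consist of one vertex of $U$. Assume the claim for some $i<j$. Let $|U|\ge2^{i+1-j}N$, and write $M=M_i$.

Apply the claim for $i$ to $U$. It gives a set $K$, necessarily of size at most $M$. For each $\rho\in K$, select exactly $n_i$ of the vertices that it provides, and call this set the \emph{cell} of $\rho$. Remove these cells from $U$, and repeat for as long as at least $2^{i-j}N$ vertices remain.

Let $I$ index the repetitions, and let $K_x$ be the set found in repetition $x\in I$. List its elements as $\rho_{x,1},\dots,\rho_{x,M}$, repeating some if necessary, and let $A_{x,b}$ be the cell of $\rho_{x,b}$. Cells with different indices $x$ are disjoint. Each repetition removes at most $Mn_i$ vertices, so
\begin{equation}\label{eq:cover}
|I|\,n_i\ge N/(2^jM).
\end{equation}
By \eqref{eq:ratio} and the choice of $C$, it follows that $|I|\ge d_i^{L_i}$.

For $b\in[M]$, let $R_b$ consist of the tuples $(y_1,\dots,y_k)\in I^k$ for which there is an edge $\{u_1,\dots,u_k\}$ with $u_s\in A_{y_s,b}$ for all $s$. Call such an edge a \emph{witness}. Each $R_b$ is invariant under permuting positions. For every $d_i$-set $X\subseteq I$, there is a nonconstant tuple in $R_b\cap X^k$. For $i\ge1$ this is $(*)$. For $i=0$ it holds because the cells are distinct singletons and $d_0>\alpha(G)$.

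Let $J$ be given by Lemma~\ref{lem:closure} with $d=d_i$, and put $K'=\bigcup_{x\in J}K_x$. We show that $K'$ satisfies the claim for $i+1$. Fix $x\in J$ and $b_0\in[M]$. By \eqref{eq:cover}, the union of the cells $A_{x',b_0}$ over all clones $x'$ of $x$ has size at least
\[
|I|\,d_i^{-L_i}n_i\ge Nd_i^{-C}=Nd_{i+1}^{-\Lambda},
\]
and hence at least $n_{i+1}$. It therefore suffices to construct an $(i+1)$-certificate for $(v,\rho_{x,b_0},K')$ whenever $x'$ is a clone of $x$ and $v\in A_{x',b_0}$.

Put $J'=J\cup\{x'\}$. For every $b\in[M]$ and every $(y_1,\dots,y_k)\in R_b\cap(J')^k$, choose a witness $\{u_1,\dots,u_k\}$ and an $i$-certificate for each $(u_s,\rho_{y_s,b},K_{y_s})$. Also choose an $i$-certificate for $(v,\rho_{x',b_0},K_{x'})$. Let $W$ be the union of all these certificates. Then $|W|\le M_{i+1}$, and $K'\subseteq W$ by Lemma~\ref{lem:closure}(a).

From now on we work in $G[W]$. We have $v\sim_i\rho_{x',b_0}$, and every vertex is $\sim_i$-equivalent to a vertex of $K'\cup K_{x'}$. So $W$ is the required certificate provided that
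\begin{equation}\label{eq:merge}
\rho_{x',b}\sim_{i+1}\rho_{x,b}\qquad\text{for every }b\in[M].
\end{equation}

Fix $b$. Every tuple $(y_1,\dots,y_k)\in R_b\cap(J')^k$ has a witness in $W$ with $u_s\sim_i\rho_{y_s,b}$ for all $s$. Take a nonconstant tuple of $R_b\cap J^k$ in which $x$ occurs, say exactly $a$ times. Replacing $x$ by $x'$ gives a tuple that is also in $R_b$.

If $a\le k-2$, then applying \eqref{eq:rule} to the witnesses of these two tuples gives \eqref{eq:merge}.

If $a=k-1$, the two tuples may be written as $(y,x,\dots,x)$ and $(y,x',\dots,x')$. The cell $A_{x,b}$ then has at least two vertices, so $i\ge1$ and every cell contains an edge. Hence the constant tuples $(x,\dots,x)$ and $(x',\dots,x')$ are in $R_b$ as well. Two applications of \eqref{eq:rule}, each to tuples differing only in the first position, give $\rho_{x,b}\sim_{i+1}\rho_{y,b}\sim_{i+1}\rho_{x',b}$. This proves \eqref{eq:merge} and the claim.
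\end{proof}

\noindent\emph{Joining the classes.}
Apply the claim with $i=j$ and $U=V(G)$. For $\rho\in K$, let $A_\rho$ be the set of all $v$ for which $(v,\rho,K)$ has a $j$-certificate. Then $|A_\rho|\ge n_j\ge N2^{-\Lambda}$.

Choose an edge inside each $A_\rho$. For each pair of distinct $\rho,\rho'\in K$, choose a vertex of $A_\rho\cap A_{\rho'}$ if there is one. Otherwise use $(*)$, with $d=2$, to choose an edge that lies in $A_\rho\cup A_{\rho'}$ and meets both sets. Whenever a vertex $v$ has been chosen as a member of $A_\rho$, take a $j$-certificate for $(v,\rho,K)$. A vertex chosen from an intersection receives both certificates. Let $W$ be the union of these certificates, so that $|W|\le M^*:=kM_j^3$.

In $G[W]$, every $\sim_j$-class contains some $\rho\in K$, and hence contains the edge chosen in $A_\rho$. If $\rho,\rho'\in K$ lie in different classes, then we cannot have chosen a common vertex for them. The edge chosen for this pair lies in the union of the two classes and meets both. Thus $G[W]$ is $j$-collapsing. \qed

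\subsection{Proof of Theorem~\ref{thm:exact}}

Let $F_1,\dots,F_p$ be all the $j$-collapsing $k$-graphs on at most $M^*$ vertices, up to isomorphism. The list is nonempty by Proposition~\ref{prop:upper}. Put
\[
H=H_{k,j}=F_1\times\dots\times F_p.
\]
Proposition~\ref{prop:prod} gives the lower bound.

For the upper bound, let $n$ be large and put $R=\lceil2^{C^*(\log n)^{1+1/j}}\rceil$. Let $G$ have $N\ge R$ vertices and $\alpha(G)<n$. Every $R$-set contains a copy of some $F_h$. By \eqref{eq:count}, one of them, say $F$, has a copy in at least $(N/R)^{M^*}/p$ of the $M^*$-sets. Each copy lies in at most $N^{M^*-v(F)}$ such sets. So a uniformly random map $V(F)\to V(G)$ sends all edges to edges with probability at least $\delta=R^{-M^*}/p$.

Put $T=v(H)$. By Jensen's inequality, after replacing one vertex by $T$ copies, the corresponding probability is at least the $T$th power of its previous value. Do this for each vertex of $F$ in turn. For the resulting blowup $F(T)$, the probability is at least $\delta^{T^{M^*}}$. A random map from $V(F(T))$ fails to be injective with probability at most $(TM^*)^2/N$. Hence $G$ contains $F(T)$ as soon as
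\[
N>(TM^*)^2\,\delta^{-T^{M^*}}=R^{O_{k,j}(1)}.
\]
The projection $H\to F$ sends edges to edges, so $H\subseteq F(T)$. Therefore $r(H,n)\le2^{O((\log n)^{1+1/j})}$. \qed

\section{A remaining question}

Let $\gamma_k(t)$ be the supremum of those $\gamma$ for which $\log r(H,n)=\Omega((\log n)^{1+\gamma})$ holds for every $k$-graph $H$ that has at most $t$ tight components and is not iterated $k$-partite. Since $M_{i+1}\le2^{O_k(M_i)}$, the number of edges of $H_{k,j}$ is at most a tower of twos of height $O_k(j)$. Theorems~\ref{thm:lower} and~\ref{thm:exact} therefore give, for large $t$,
\[
\Omega_k(1/\log t)\le\gamma_k(t)\le O_k(1/\log^*t),
\]
where $\log^*$ is the iterated logarithm. We do not know the correct order of $\gamma_k(t)$.

\end{document}
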